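\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{lmodern,microtype,booktabs}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\add}{\mathsf{add}}
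\newcommand{\del}{\mathsf{del}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\eps}{\epsilon}

\title{Localized Chow Filtering and the $3\eta/2$ Threshold\\ for Learning with Nasty Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Blanc recently showed that a learner who knows the marginal distribution can reach error $\eta+\eps$ when an $\eta$ fraction of its training set is replaced adversarially (nasty noise). For geometric concepts under the Gaussian distribution, the known algorithms with this guarantee take time $d^{\poly(1/\eps)}$. In time $\poly(d,1/\eps)$, the best published error for intersections of halfspaces is about $\eta^{1/11}$.

We show that the threshold for polynomial time is $3\eta/2$. For every constant $\mu>0$, we learn any function of a constant number of halfspaces to error $(3/2+\mu)\eta+\eps$ in time $\poly(d,1/\eps)$. The same holds for low-dimensional convex sets and for multiclass linear classifiers with a constant number of classes. Conversely, statistical query algorithms need superpolynomial complexity to reach error $(3/2-\mu)\eta$, already for three halfspaces. The extra $\eta/2$ is caused by corrupted features: if only labels are corrupted, error $(1+\mu)\eta+\eps$ is achievable in polynomial time.

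The main tool is a variant of the Chow filter of Chandrasekaran et al., which we use to choose the directions of a random Gaussian localization.
\end{abstract}

\newpage

\section{Introduction}

A basic goal of robust learning is to recover a classifier from data that an adversary has edited. The strongest standard model is nasty noise \cite{BEK02}, also called bounded contamination. The adversary inspects a clean sample labeled by a target $f^*$ and replaces an $\eta$ fraction of it with arbitrary labeled points. The statistical limits of this model were found only recently. Blanc \cite{Bla26} proved that the optimal error of a randomized hypothesis is $\eta$ when the marginal is known, and $3\eta/2$ when it is not.

The computational limits are much less clear, even for Gaussian marginals. Klivans, Stavropoulos, Tikhonov, and Vasilyan \cite{KSTV26} reach error $\eta+\eps$ for functions of $k$ halfspaces in time $d^{\widetilde O(k^2/\eps^2)}$. To make the error proportional to $\eta$ one must take $\eps=O(\eta)$, so this is polynomial only for constant noise rates. Algorithms that run in time $\poly(d,1/\eps)$ go back to Diakonikolas, Kane, and Stewart \cite{DKS18}. They achieve error $O(\eta)$ for one halfspace, but only $\widetilde O(\eta^{1/11})$ for intersections of a constant number of halfspaces. To our knowledge, no polynomial-time algorithm with error $O(\eta)$ has been published for two halfspaces, and no hardness result rules out error arbitrarily close to $\eta$.

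The obstacle is that polynomials of constant degree approximate a concept only up to constant additive error. They cannot resolve a region of mass $\eta$. One can try to zoom in on such a region using low-degree moments, but an adversary who controls the features can plant large moments in many irrelevant directions.

In this work, we close the gap from both sides. We give a polynomial-time algorithm with error arbitrarily close to $3\eta/2$, and a statistical query (SQ) lower bound against every smaller constant. Thus, for these classes, knowing the marginal improves the optimal error from $3\eta/2$ to $\eta$, but efficient SQ learners cannot collect any of the improvement.

Our starting point is the \emph{Iterative Chow Filtering} method of Chandrasekaran, Gkrinias, Klivans, Stavropoulos, and Vasilyan \cite{CGKSV26}, designed for learning under distribution shift. They filter each side of a classifier separately until its polynomial expectations are \emph{multiplicatively} dominated by those of a reference distribution. They then use $\mathcal L_1$ sandwiching to turn domination into an error bound. We apply this idea to each label class, at the scale of that class's own mass, inside a sequence of shrinking Gaussians.

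\subsection{Our Results}

Let $\gamma$ be the standard Gaussian measure on $\R^d$, and let $\gamma_k$ be its analogue on $\R^k$. Labels lie in $[K]=\{1,\dots,K\}$. The error of a randomized hypothesis $h$ is $\err(h)=\Prb[h(x)\ne f^*(x)]$, over $x\sim\gamma$ and the randomness of $h$. Table~\ref{tab:results} compares our results with earlier work.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
\textbf{Reference} & \textbf{Noise} & \textbf{Error} & \textbf{Time}\\
\midrule
\cite{DKS18} (intersections only) & Nasty & $\widetilde O(\eta^{1/11})+\eps$ & $\poly(d,1/\eps)$\\
\cite{KSTV25} & Nasty & $2\eta+\eps$ & $d^{\poly(1/\eps)}$\\
\cite{KSTV26} & Nasty & $\eta+\eps$ & $d^{\widetilde O(1/\eps^2)}$\\
\cite{DKM26,DIKM26} & Labels only & $(1+\mu)\mathrm{opt}+\eps$ & $\poly(d)\,2^{\mathrm{polylog}(1/\eps)}$\\
\midrule
Theorem~\ref{thm:upper-intro} & Nasty & $(3/2+\mu)\eta+\eps$ & $\poly(d,1/\eps)$\\
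Theorem~\ref{thm:lower-intro} (SQ, $k\ge3$) & Nasty & $(3/2-\mu)\eta$ & $d^{\Omega(\sqrt{\log(1/\eta)})}$\\
\bottomrule
\end{tabular}
\caption{Learning functions of $k$ halfspaces under the Gaussian distribution, for constant $k$ and $\mu$. In the fourth row the error is measured against the noisy labels.}
\label{tab:results}
\end{table}

It is convenient to give the adversary separate budgets for deletions and insertions.

\begin{definition}[Contamination]
A clean sample $S^\circ$ consists of $n$ independent examples $(x,f^*(x))$ with $x\sim\gamma$. An \emph{$(\eta_-,\eta_+)$-contamination} of $S^\circ$ is any multiset obtained by deleting at most $\eta_-n$ examples and inserting at most $\eta_+n$ arbitrary labeled examples. Nasty noise of rate $\eta$ is covered by $\eta_-=\eta_+=\eta$. \emph{Label noise} of rate $\eta$ changes the labels of at most $\eta n$ examples and nothing else.
\end{definition}

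Our algorithm applies to the following concepts. For $F\colon\R^k\to[K]$, let $\partial_rF$ be the set of points $u$ such that $F$ is not constant on the open ball of radius $r$ around $u$.

\begin{definition}[Regular Family]\label{def:regular}
Let $\sigma\ge1$. A family $\calF$ of Borel maps $\R^k\to[K]$ is \emph{$\sigma$-regular} if for every $F\in\calF$:
\begin{enumerate}
\item the map $u\mapsto F(Au+c)$ is in $\calF$ for all $A\in\R^{k\times k}$ and $c\in\R^k$;
\item $\gamma_k(\partial_rF)\le\sigma r$ for all $r>0$.
\end{enumerate}
For $d\ge k$, its concept class is $\calC_d(\calF)=\{x\mapsto F(Wx):F\in\calF,\ W\in\R^{k\times d}\}$.
\end{definition}

Arbitrary functions of $s$ halfspaces in $\R^k$ form an $s$-regular family, since $\partial_rF$ is covered by $s$ slabs of width $2r$. This includes all functions of $k$ halfspaces in $\R^d$, and $K$-class linear classifiers (take $k=K$ and $s=K^2$). Indicators of Borel convex sets in $\R^k$ are $O(k^{1/4})$-regular by Ball's bound on Gaussian surface area \cite{Bal93}.

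\begin{theorem}[Upper Bound, see Theorem~\ref{thm:main}]\label{thm:upper-intro}
Fix a regular family $\calF$ and a constant $\mu>0$. The class $\calC_d(\calF)$ can be learned under nasty noise of rate $\eta$ to error $(3/2+\mu)\eta+\eps$, with sample complexity and runtime $\poly(d,1/\eps,\log(1/\delta))$ and failure probability $\delta$. The algorithm does not need to know $\eta$.
\end{theorem}

\begin{theorem}[Lower Bound, see Theorem~\ref{thm:sq}]\label{thm:lower-intro}
Fix $\mu>0$, let $\eta$ be small enough, and let $d$ be large enough. An SQ algorithm that learns Boolean functions of three halfspaces under nasty noise of rate $\eta$ to error $(3/2-\mu)\eta$ must make $2^{\Omega(\sqrt d)}$ queries or use tolerance $d^{-\Omega(\mu\sqrt{\log(1/\eta)})}$.
\end{theorem}

The exponent in the lower bound is unbounded as $\eta\to0$. Hence no SQ algorithm of complexity $\poly(d,1/\eps)$ has error $c\eta+\eps$ for a constant $c<3/2$.

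\paragraph{Deletions and Insertions.}
With separate budgets, our error is $\eta_-+\eta_+/2+\frac\mu2(\eta_-+\eta_+)+\eps$. When the adversary can only insert points, this approaches $\eta_+/2$. That value is information-theoretically optimal \cite{CDFSS99,Bla26}.

\paragraph{Contamination versus Label Noise.}
For additive error, polynomial approximation handles contamination about as well as it handles label noise \cite{KSTV25,KSTV26}. Our results show that the two models differ at error $\Theta(\eta)$. Under label noise, changing the last step of our algorithm gives error $(1+\mu)\eta+\eps$ for binary concepts. Theorem~\ref{thm:lower-intro} rules this out for efficient SQ algorithms under nasty noise.

\subsection{Our Techniques}

\paragraph{A Transfer Lemma for One Label.}
Fix a label $y$ and let $\theta_y$ be the fraction of the examples with label $y$ that are genuine. Suppose that these examples had the same low-degree moments as $\gamma$ along the hidden subspace $V$ of $f^*$. An upper sandwiching polynomial for $\one\{f^*=y\}$ would then give
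\begin{equation}\label{eq:informal}
\theta_y\le\gamma(f^*=y)+O(\alpha),
\end{equation}
where $\alpha$ is the sandwiching error. Summing over $y$ gives $\sum_y\theta_y\le1+O(K\alpha)$, which says that the labels carry almost no information about $f^*$. In that case we can afford to ignore $x$ and predict from the label counts alone. The bound \eqref{eq:informal} is relative to the mass of label $y$, however small that mass is. So a constant $\alpha$, and hence a constant degree, suffices.

If \eqref{eq:informal} fails, we want a direction correlated with $V$. Here we use the Chow filter. We downweight the examples with label $y$ until their normalized second moments are at most a constant times the Gaussian ones. Genuine examples survive, because they are Gaussian outside $V$. The Chow parameters of the surviving examples have bounded norm, so only a constant number of directions can influence them.

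\begin{lemma}[Informal, see Theorem~\ref{thm:filter} and Lemma~\ref{lem:quiet}]
One can efficiently compute a subspace $U$ of constant dimension with the following property. Either $U$ has constant correlation with $V$, or every label satisfies \eqref{eq:informal} or has negligible mass compared with the noise.
\end{lemma}

\paragraph{Localization.}
To classify a point $x$, we reveal its projection onto $U$ with Gaussian noise added. The posterior of $x$ is again Gaussian. We reweight the training set to match this posterior and repeat. Each round in which $U$ is correlated with $V$ shrinks the posterior along $V$ by a constant factor, so only $O(\log(1/\eps))$ such rounds can matter. Each round costs a constant factor in sample size, because $U$ has constant dimension. The total cost is therefore $\poly(1/\eps)$.

We cannot tell which rounds satisfy \eqref{eq:informal}, and the adversary can keep producing directions forever. We therefore stop at a random depth. A martingale argument shows that the other rounds then contribute only $\mu\eta$ to the error. This is stronger than the obvious bound of $\mu$, and it is what preserves the constant $3/2$.

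\paragraph{Hiding a Slab.}
For the lower bound, the target is $1$ on a thin slab of mass $\eta$ in a random direction. The adversary deletes the slab. It then repairs the first $\Omega(\mu\sqrt{\log(1/\eta)})$ moments by moving an additional mass of only $O(\mu\eta)$. An efficient SQ learner cannot find the hole and loses $\eta$ there. The insertion budget is still available. The adversary uses it to make a second region of mass $\eta$ carry both labels, which costs the learner another $\eta/2$.

\subsection{Related Work}

\paragraph{Learning with Contamination.}
Outlier removal for robustly learning halfspaces was introduced in \cite{KLS09} and combined with localization in \cite{ABL17}. The work \cite{DKS18} estimates Chow parameters robustly and obtains the bounds quoted above. Iterative polynomial filtering \cite{KSTV25} and its weighted version \cite{KSTV26} cover many more classes than we do, with a degree that grows as $\eps\to0$. Randomized predictions from label counts go back to \cite{CDFSS99}. Our last step is a multiclass version of the rules that Blanc \cite{Bla26} uses to reach $3\eta/2$ with an empirical risk minimization oracle.

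\paragraph{Multi-Index Models with Label Noise.}
Daniely \cite{Dan15} gave an approximation scheme for homogeneous halfspaces, and \cite{DIKZ25} learns multi-index models by growing a subspace iteratively. Closest to our algorithm are the recursive partitioning methods of Diakonikolas, Kane, and Ma \cite{DKM26} and of Diakonikolas, Iakovidis, Kane, and Ma \cite{DIKM26}. They also split space along directions of moment discrepancy and then apply sandwiching. The latter paper uses a class of concepts much like Definition~\ref{def:regular}, and it freezes coordinates along which a cell is thin, as our analysis does. These results concern label noise, allow more general marginals, and take time quasipolynomial in $1/\eps$. Our cells are those of a discrete stochastic localization \cite{Eld13,EM22}.

\paragraph{Statistical Query Lower Bounds.}
We use the SQ model of Kearns \cite{Kea98}, the pairwise correlation method of \cite{FGRVX17}, and the hidden-direction construction of \cite{DKS17}. The new ingredient is the one-dimensional distribution that hides a deleted slab at almost no extra cost.

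\section{Preliminaries}

\paragraph{Notation.}
For a measure $\nu$ and a function $\phi$, we write $\nu(\phi)=\int\phi\,d\nu$. We write $\iota\le\nu$ if $\nu-\iota$ is a nonnegative measure. Norms and inner products of functions are taken in $L^2(\gamma)$. The orthogonal projection onto $V$ is $P_V$, and $H_{\mathbf j}$ denotes the orthonormal Hermite polynomial with multi-index $\mathbf j$. A subspace $V$ is \emph{$\beta$-orthogonal} to $U$ if $\|P_Uv\|^2\le\beta$ for every unit vector $v\in V$. Algorithms use real arithmetic, with exact eigendecompositions and Gaussian sampling.

\begin{definition}[Upper Sandwiching Degree]
Let $\ell(\alpha)$ be the least integer $\ell\ge1$ with the following property. For all $F\in\calF$ and $y\in[K]$, some polynomial $p$ of degree at most $\ell$ satisfies $p\ge\one\{F=y\}$ on $\R^k$ and $\gamma_k(p)\le\gamma_k(F=y)+\alpha$.
\end{definition}

Every $\sigma$-regular family has $\ell(\alpha)=O(k^2\sigma^2/\alpha^4)$; see Lemma~\ref{lem:sandwich}.

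\section{Chow Filtering for Finding Directions}\label{sec:filter}

This section gives the subroutine that we run on each label class. Given $k,\ell\ge1$ and $\alpha\in(0,1/4]$, set
\begin{gather*}
R_0^2=\frac{3k}{\alpha^2},\qquad \kappa_1=\frac{5R_0^2}{\alpha},\qquad \lambda_1=\frac{2\kappa_1}{\alpha},\qquad L_1=\Bigl\lceil\frac{2k}{\alpha}\Bigr\rceil,\qquad R^2=\frac{9k\lambda_1}{\alpha},\\
\kappa_2=\frac{4(2+k+R^2+R_0^2)^\ell}{\alpha},\qquad\lambda_2=\frac{\kappa_2}{\alpha},\qquad\vartheta=\frac{\alpha^2}{8k\,9^\ell},\qquad\beta=\frac{\vartheta}{\ell\lambda_2}.
\end{gather*}
None of these depends on $d$ or $\eps$. To \emph{downweight} a finitely supported measure $w$ by a score $s\ge0$ means to multiply $w$ by $1-s/s_{\max}$, where $s_{\max}>0$ is the maximum of $s$ on the support of $w$.

\begin{theorem}[Filtered Chow Transfer]\label{thm:filter}
Let $\nu$ be a probability measure on $n$ points of $\R^d$. Algorithm~\ref{alg:filter} runs in time $\poly(n,(d+1)^\ell)$ and returns a subspace $U$ of dimension at most $L_1+1/\beta$ with the following property. Let $V$ be any subspace of dimension at most $k$ that is $\beta$-orthogonal to $U$. Let $\iota\le\nu$ be any measure such that
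\begin{enumerate}
\item[(a)] $\iota((u\cdot g)^2)\le\kappa_1$ for every unit vector $u\perp V$, and
\item[(b)] $\iota(q^2\,\one\{\|P_Vg\|\le R\})\le\kappa_2\|q\|^2$ for every polynomial $q$ of degree at most $\ell$.
\end{enumerate}
Then every polynomial $p\ge0$ of degree at most $\ell$ that depends only on $P_Vg$ and has $\gamma(p)\le2$ satisfies
\[
\iota(\{p\ge1\})\le\gamma(p)+4\alpha.
\]
\end{theorem}

\begin{algorithm}[ht]
\caption{Chow Filtering for Finding Directions}\label{alg:filter}
\begin{algorithmic}[1]
\Require A finitely supported probability measure $\nu$ on $\R^d$.
\Ensure A subspace $U\subseteq\R^d$.
\State $w\gets\nu$.
\While{the matrix $w(gg^\top)$ has at least $L_1$ eigenvalues above $\lambda_1$}
\State Let $(\varrho_j,u_j)_{j\le L_1}$ be its top eigenpairs. Downweight $w$ by $\frac1{L_1}\sum_j(u_j\cdot g)^2/\varrho_j$.
\EndWhile
\State Let $U_1$ be the span of the eigenvectors of $w(gg^\top)$ with eigenvalue above $\lambda_1$.
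\While{some $q$ of degree at most $\ell$ has $\|q\|=1$ and $w(q^2)>\lambda_2$}
\State Downweight $w$ by $q^2/w(q^2)$.
\EndWhile
\State $\Theta\gets\sum_{1\le|\mathbf j|\le\ell}w(H_{\mathbf j})H_{\mathbf j}$ and $J\gets\gamma(\nabla\Theta\,\nabla\Theta^\top)$.
\State Let $U_2$ be the span of the eigenvectors of $J$ with eigenvalue above $\vartheta$.
\State \Return $U_1+U_2$.
\end{algorithmic}
\end{algorithm}

\paragraph{Proof Overview.}
Think of $\iota$ as the genuine examples. In both loops, the score has integral $1$ under $w$ and at most $\alpha$ under the surviving part of $\iota$. So each loop removes at most $\alpha$ of the mass of $\iota$. After the first loop, genuine examples that lie far out along $V$ would force $U_1$ to correlate with $V$. After the second, $\Theta$ has bounded norm, and any dependence of $\Theta$ on $V$ would force $U_2$ to correlate with $V$. The proof is in Appendix~\ref{app:filter}.

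\paragraph{Comparison with Prior Filtering Algorithms.}
Filtering a single class up to a large multiplicative slack, and then transferring error through a sandwiching polynomial, follows \cite{CGKSV26}. There the filtered set is the output. Here we keep only the directions, so filtering losses never enter the final label counts. The first loop adapts the subspace isotropic filter for list-decodable mean estimation \cite{DKKLT21}. The matrix $J$ is the influence matrix of \cite{DKKTZ21}.

\section{Learning with Contamination}\label{sec:learning}

Fix a $\sigma$-regular family and $\mu\in(0,1)$, and set $\alpha=\mu/(70K)$ and $\ell=\ell(\alpha)$. From now on, a \emph{constant} is a quantity that depends only on $k,K,\sigma,\mu$.

A \emph{cell} is a pair $(m,M)$ with $m\in\R^d$ and $M\in\R^{d\times d}$ invertible. It represents the Gaussian $\mathcal N(m,MM^\top)$, which is standard in the \emph{local coordinates} $g(x)=M^{-1}(x-m)$. Let $\omega(x)$ be the density of this Gaussian with respect to $\gamma$. For the contaminated sample $S$ and each label $y$, define
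\[
\nu_y=\frac1n\sum_{x:(x,y)\in S}\omega(x)\,\delta_{g(x)},\qquad a_y=\nu_y(\R^d),\qquad a=\sum_ya_y,
\]
where $\delta_g$ is the unit point mass at $g$. The algorithm uses only ratios of these quantities, so it does not need to know $n$.

\paragraph{Algorithm Sketch.}
The learner stores $S$, which we may assume is nonempty. Its hypothesis is Algorithm~\ref{alg:predict}. The depths $T_0<T=O(\log(2/\eps))$ are set in Appendix~\ref{app:learning}.

\begin{algorithm}[ht]
\caption{Prediction by Localization}\label{alg:predict}
\begin{algorithmic}[1]
\Require The sample $S$ and a point $x\in\R^d$.
\Ensure A label in $[K]$.
\State Draw $\mathbf t$ uniformly from $\{T_0+1,\dots,T\}$, and set $(m,M)\gets(0,I)$.
\For{$\mathbf t$ rounds}
\State Run Algorithm~\ref{alg:filter} on $\nu_y/a_y$ for each $y$ with $a_y>0$.
\State Let $P$ be the projection onto the sum of the returned subspaces.
\State Draw $\xi\sim\gamma$ and set $z\gets P(g(x)+\xi)$.
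\State $(m,M)\gets\bigl(m+Mz/2,\ M(I-P/2)^{1/2}\bigr)$.
\EndFor
\State In the final cell, give each label $y$ with $a_y>a/3$ probability $\frac32-\frac{a}{2a_y}$. Add the remaining probability to a label with the largest $a_y$. \label{line:rule}
\State \Return a label drawn from this distribution.
\end{algorithmic}
\end{algorithm}

Line~\ref{line:rule} is well defined. Each of the numbers $\frac32-\frac a{2a_y}$ is at most $1$, and at most two labels have $a_y>a/3$. If $y$ and $y'$ both do, their numbers sum to at most $3-2a/(a_y+a_{y'})\le1$.

For the analysis, give each example $x$ weight $\omega(x)/n$. Let $\add$ and $\del$ be the total weights of the inserted and the deleted examples. Let $i_y$ be the weight of the clean examples with label $y$ that were not deleted, so that $\add=a-\sum_yi_y$. Put $\theta_y=i_y/a_y\in[0,1]$, with $\theta_y=0$ if $a_y=0$. The \emph{minority mass} and the \emph{advantage} of the cell are
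\[
b=a-\max_ya_y,\qquad \Adv=\max_{s\ge0}\Bigl(\sum_y\theta_y\min\{a_y,s\}-s\Bigr).
\]
The advantage measures how much the labels in the cell reveal about $f^*$. We have
\begin{equation}\label{eq:adv}
0\le\Adv\le b\le\add+\Adv.
\end{equation}
The first inequality takes $s=0$. The second holds because the heaviest label contributes at most $s$ to the sum. The third takes $s=\max_ya_y$.

\begin{lemma}[Error in a Cell]\label{lem:cell}
Let $\pi_y$ be the probability that $f^*=y$ under the Gaussian of a cell. Suppose that each $\pi_y$ is within $\zeta$ of the weight of the examples of $S^\circ$ with label $y$.
\begin{enumerate}
\item The rule in line~\ref{line:rule} has error at most $\del+\frac12\add+\frac32\Adv+K\zeta$ in the cell.
\item If $K=2$ and $S$ arises from label noise, then the rule that predicts $y$ with probability $a_y/a$ has error at most $\add+2\Adv+\zeta$ in the cell.
\end{enumerate}
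\end{lemma}

\begin{proof}
Let $h_y$ be the probability of predicting $y$. The error is $\sum_y\pi_y(1-h_y)$, which is at most $\del+K\zeta+\sum_yi_y(1-h_y)$. Line~\ref{line:rule} ensures that $a_y(\frac32-h_y)\le\frac32\min\{a_y,a/3\}$. Taking $s=a/3$ in the definition of $\Adv$ gives
\[
\sum_yi_y\Bigl(\frac32-h_y\Bigr)\le\frac32\sum_y\theta_y\min\{a_y,a/3\}\le\frac a2+\frac32\Adv.
\]
Subtracting $\frac12\sum_yi_y=\frac12(a-\add)$ proves the first claim.

For the second, view each changed label as one deletion and one insertion. The weights of the two labels in $S^\circ$ are $c_1=i_1+a_2-i_2$ and $c_2=i_2+a_1-i_1$. Hence the error is at most $\zeta$ plus
\[
\frac{c_1a_2+c_2a_1}{a}=\add+\frac{2a_1a_2}{a}(\theta_1+\theta_2-1)\le\add+2\Adv.
\]
The last step uses $a_1a_2/a\le\min\{a_1,a_2\}$, $\Adv\ge0$, and the choice $s=\min\{a_1,a_2\}$.
\end{proof}

It remains to show that the final cell has small advantage on average. This is the main step, and we prove it in Appendix~\ref{app:learning}.

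\begin{lemma}[Small Advantage]\label{lem:advantage}
There is a constant $C$ such that the following holds for all $\eps,\delta\in(0,1)$ and $f^*\in\calC_d(\calF)$. If $n\ge d^{8\ell}(2/\eps)^C\log(2/\delta)$, then with probability at least $1-\delta$ over $S^\circ$, for every $(\eta_-,\eta_+)$-contamination $S$, the final cell of Algorithm~\ref{alg:predict} satisfies
\[
\E[\del]\le\eta_-,\qquad\E[\add]\le\eta_+,\qquad\E[\Adv]\le\frac\mu4(\eta_-+\eta_+)+\frac\eps4,\qquad\E[K\zeta]\le\frac\eps4.
\]
Here $\zeta$ is the least value allowed in Lemma~\ref{lem:cell}, and the expectations are over $x\sim\gamma$ and the randomness of the algorithm.
\end{lemma}

\begin{theorem}[Learning with Contamination]\label{thm:main}
Let $\calF$ be $\sigma$-regular and $f^*\in\calC_d(\calF)$. Let $\mu,\eps,\delta\in(0,1)$, and let $n$ be as in Lemma~\ref{lem:advantage}. With probability at least $1-\delta$ over $S^\circ$, the following hold.
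\begin{enumerate}
\item For every $(\eta_-,\eta_+)$-contamination $S$, the hypothesis of Algorithm~\ref{alg:predict} has error at most
\[
\eta_-+\frac{\eta_+}{2}+\frac\mu2(\eta_-+\eta_+)+\eps.
\]
\item If $K=2$ and $S$ arises from label noise of rate $\eta$, then replacing line~\ref{line:rule} by the probabilities $a_y/a$ gives error at most $(1+\mu)\eta+\eps$.
\end{enumerate}
Each prediction takes time $T\cdot\poly(|S|,(d+1)^\ell)$.
\end{theorem}

\begin{proof}
Suppose that $x\sim\mathcal N(m,MM^\top)$. Then $g(x)$ is standard Gaussian, and its law given $z=P(g(x)+\xi)$ is $\mathcal N(z/2,I-P/2)$. By induction, the law of $x$ given the observations so far is the Gaussian of the current cell. The output depends on $x$ only through these observations. So the error of the hypothesis is the expected error in the final cell. Both bounds now follow from Lemmas~\ref{lem:cell} and~\ref{lem:advantage}, with $\eta_-=\eta_+=\eta$ in the second. The runtime follows from Theorem~\ref{thm:filter}.
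\end{proof}

\section{A Matching Statistical Query Lower Bound}

An SQ algorithm accesses a distribution $\mathcal P$ on labeled examples through queries $\phi$ with values in $[-1,1]$. It receives $\mathcal P(\phi)$ up to an adversarial additive error, called the tolerance. We model nasty noise by letting $\mathcal P$ be any distribution within total variation distance $\eta$ of the clean one. By a coupling, a nasty adversary can produce independent samples from such a $\mathcal P$ while replacing an $\eta+o(1)$ fraction of the sample with high probability.

\begin{theorem}[SQ Lower Bound]\label{thm:sq}
For every $\mu\in(0,1)$ there is $\eta_0>0$ such that the following holds for all $\eta\in(0,\eta_0]$ and $d\ge d_0(\eta,\mu)$. Consider an SQ algorithm with the following guarantee. For every Boolean function $f^*$ of three halfspaces in $\R^d$, and every $\mathcal P$ within total variation distance $\eta$ of the law of $(x,f^*(x))$ with $x\sim\gamma$, it outputs with probability at least $2/3$ a randomized hypothesis of error at most $(3/2-\mu)\eta$. Then the algorithm makes more than $e^{\sqrt d/16}$ queries or uses tolerance less than $3d^{-m/8}$, where $m=\lfloor\frac{\mu}{50}\sqrt{\ln(1/\eta)}\rfloor$.
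\end{theorem}

The proof is in Appendix~\ref{app:sq}.

\section*{Limitations and Future Work}

The exponent of $d$ in our algorithm is polynomial in $k,K,\sigma,1/\mu$, but the exponent of $1/\eps$ is exponential in a polynomial of these parameters. The hypothesis is improper and stores the training set. The lower bound holds in the SQ model, while the algorithm is stated with direct access to samples; hardness under a cryptographic assumption would be a stronger converse. The hard instance uses three halfspaces and is not convex. For one or two halfspaces, and for convex sets, we only locate the best polynomial-time constant between $1$ and $3/2$. Our analysis also relies on independence of orthogonal Gaussian coordinates, and we leave other marginals open.

\appendix

\section{Extended Preliminaries}

\begin{fact}\label{fact:hermite}
Let $q$ be a polynomial of degree at most $\ell$ on $\R^d$.
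\begin{enumerate}
\item $\|q\|\le3^\ell\gamma(|q|)$.
\item For every subspace $V$ and $g\sim\gamma$, we have $\E[q(g)^2\mid P_Vg]\le3(2+\dim V+\|P_Vg\|^2)^\ell\|q\|^2$. In particular, $q(g)^2\le3(2+d+\|g\|^2)^\ell\|q\|^2$ for every $g$.
\end{enumerate}
\end{fact}

\begin{proof}
The first item follows from Gaussian hypercontractivity, $\|q\|_4\le3^{\ell/2}\|q\|_2$, and H\"older's inequality, $\|q\|_2\le\|q\|_1^{1/3}\|q\|_4^{2/3}$. For the second, let $r=\dim V$ and $u\in\R^r$. Mehler's formula gives
\[
\sum_{\mathbf j}\varrho^{|\mathbf j|}H_{\mathbf j}(u)^2=(1-\varrho^2)^{-r/2}e^{\varrho\|u\|^2/(1+\varrho)}\le e^{\varrho(r+\|u\|^2)}\qquad(0<\varrho\le1/2).
\]
With $\varrho=1/(2+r+\|u\|^2)$ we get $\sum_{|\mathbf j|\le\ell}H_{\mathbf j}(u)^2\le3(2+r+\|u\|^2)^\ell$. Now write $q=\sum_{\mathbf j}H_{\mathbf j}(P_Vg)\,q_{\mathbf j}(P_{V^\perp}g)$, where $\sum_{\mathbf j}\|q_{\mathbf j}\|^2=\|q\|^2$, and apply Cauchy--Schwarz.
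\end{proof}

Bounds like the next one are known \cite{KSV26}. We include a short proof by the mollification method of \cite{DKN10}.

\begin{lemma}\label{lem:sandwich}
A $\sigma$-regular family has $\ell(\alpha)=O(k^2\sigma^2/\alpha^4)$ for $\alpha\in(0,1)$.
\end{lemma}

\begin{proof}
Let $r=\alpha/(4\sigma)$ and $\phi(u)=\max\{0,1-\mathrm{dist}(u,\{F=y\})/r\}$. Then $\phi\ge\one\{F=y\}$, $\phi$ is $1/r$-Lipschitz, and $\gamma_k(\phi)\le\gamma_k(F=y)+\alpha/4$.

Let $Z\in\R^k$ have independent coordinates with density proportional to $(\sin(z/4)/z)^4$. This density has finite variance $c^2$, and its Fourier transform is supported in $[-1,1]$. Set $\Lambda=8c\sqrt k/(\alpha r)$ and $\psi(u)=\E[\phi(u+Z/\Lambda)]$. Then $|\psi-\phi|\le\alpha/8$. The function $\psi$ is bounded by $1$ and has spectrum in $[-\Lambda,\Lambda]^k$. By Bernstein's inequality, its $j$-th derivative in any unit direction is at most $(\Lambda\sqrt k)^j$.

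For even $\ell$, the Taylor polynomial $\psi_0$ of $\psi$ at the origin of degree $\ell-1$ therefore satisfies $|\psi-\psi_0|\le Q$, where $Q(u)=(\Lambda\sqrt k\|u\|)^\ell/\ell!$ is a polynomial. Since $\gamma_k(\|u\|^\ell)\le(k+\ell)^{\ell/2}$, we have $\gamma_k(Q)\le2^{-\ell}\le\alpha/4$ once $\ell\ge\max\{k,8e^2\Lambda^2k,\log_2(4/\alpha)\}$. The polynomial $p=\psi_0+Q+\alpha/8$ satisfies $p\ge\phi$ and $\gamma_k(p)\le\gamma_k(\phi)+3\alpha/4$.
\end{proof}

\section{Chow Filtering for Finding Directions}\label{app:filter}

\begin{proof}[Proof of Theorem~\ref{thm:filter}]
Each downweighting removes a point from the support, so there are at most $n$ of them. The test in the second loop is an eigenvalue computation for the matrix $(w(H_{\mathbf j}H_{\mathbf j'}))$. This gives the runtime.

For the final $w$ we have $\|\Theta\|^2=w(\Theta)\le w(\Theta^2)^{1/2}\le\sqrt{\lambda_2}\,\|\Theta\|$. Hence
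\[
\mathrm{tr}\,J=\gamma(\|\nabla\Theta\|^2)\le\ell\|\Theta\|^2\le\ell\lambda_2.
\]
So $\dim U_2\le\ell\lambda_2/\vartheta=1/\beta$, while $\dim U_1<L_1$.

We follow $\iota$ through the algorithm by multiplying it by the same factors as $w$. It then stays below $w$, and (a) and (b) remain true. Every score $s$ has $w(s)=1$. If the current $\iota$ has $\iota(s)\le\alpha$, then in that step it loses at most $\alpha$ times the mass that $w$ loses. If this holds throughout a loop, then $\iota$ loses at most $\alpha$ in that loop.

\paragraph{The first loop.}
Let $Y$ be the span of $u_1,\dots,u_{L_1}$, with the inner product $(e,e')\mapsto w((e\cdot g)(e'\cdot g))$. The score equals $\frac1{L_1}\sum_j(e_j\cdot g)^2$ for every basis $(e_j)$ of $Y$ that is orthonormal in this inner product. Choose one with at least $L_1-k$ vectors in $V^\perp$. Each of these has $\|e_j\|^2\le1/\lambda_1$, so $\iota((e_j\cdot g)^2)\le\kappa_1/\lambda_1$ by (a). Each of the others has $\iota((e_j\cdot g)^2)\le w((e_j\cdot g)^2)=1$. Thus $\iota(s)\le\kappa_1/\lambda_1+k/L_1\le\alpha$.

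\paragraph{Truncation along $V$.}
Let $\iota_1$ be what remains of $\iota$ after the first loop. Let $D$ be the maximum of $\iota_1((v\cdot g)^2)^{1/2}$ over $v\in V$ with $\|v\|\le1$. By (a), every vector $u$ satisfies $\iota_1((u\cdot g)^2)^{1/2}\le(D+\sqrt{\kappa_1})\|u\|$.

Split a unit vector $v\in V$ as $(v-P_{U_1}v)+P_{U_1}v$. The first part is orthogonal to $U_1$, so its second moment under $w$ is at most $\lambda_1$. The second part has norm at most $\sqrt\beta\le1/2$. Therefore $D\le\sqrt{\lambda_1}+(D+\sqrt{\kappa_1})/2$, which gives $D\le3\sqrt{\lambda_1}$. By Markov's inequality, $\iota_1(\|P_Vg\|>R)\le9k\lambda_1/R^2=\alpha$. We discard this part of $\iota_1$.

\paragraph{The second loop.}
By (b), the measure that we now follow gives each score an integral of at most $\kappa_2/\lambda_2=\alpha$. In total, $\iota$ has lost at most $3\alpha$. Since $p\ge0$, the final $w$ satisfies $\iota(\{p\ge1\})\le w(p)+3\alpha$.

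\paragraph{The transfer.}
Let $\Theta_V=\E[\Theta(g)\mid P_Vg]$ for $g\sim\gamma$. It has mean zero. Let $v_1,v_2,\dots$ be an orthonormal basis of $V$. The Gaussian Poincar\'e inequality and Jensen's inequality give
\[
\|\Theta_V\|^2\le\sum_j\|\partial_{v_j}\Theta\|^2=\sum_jv_j^\top Jv_j\le k(\vartheta+\beta\,\mathrm{tr}\,J)\le2k\vartheta=\frac{\alpha^2}{4\cdot9^\ell}.
\]
By Fact~\ref{fact:hermite}, $\|p\|\le2\cdot3^\ell$. Expanding $p$ in Hermite polynomials,
\[
w(p)=w(\R^d)\,\gamma(p)+\langle\Theta,p\rangle\le\gamma(p)+\langle\Theta_V,p\rangle\le\gamma(p)+\alpha.\qedhere
\]
\end{proof}

\section{Learning with Contamination}\label{app:learning}

This appendix proves Lemma~\ref{lem:advantage}. Write $f^*(x)=F(Wx)$ with $F\in\calF$. By affine closure, we may take the rows of $W$ to be orthonormal. Two small parameters $\tau,\zeta_*\in(0,1)$ will be chosen at the end. Set
\[
L=K\Bigl(L_1+\frac1\beta\Bigr),\quad T_0=\Bigl\lceil\frac{4k}\beta\ln\frac2\tau\Bigr\rceil,\quad T=T_0+\Bigl\lceil\frac{T_0}\alpha\Bigr\rceil,\quad B=3\bigl(2+d+R^2+R_0^2(d+1)\bigr)^\ell.
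\]

Let $\calE_j$ be the family of Boolean combinations of $j$ sets of the form $\{q>0\}$ with $\deg q\le2\ell$. It is invariant under invertible affine changes of coordinates, and $\calE_5$ has VC dimension $O((d+1)^{2\ell})$. By the VC theorem, a sample of size $O(((d+1)^{2\ell}+\log(K/\delta))/\zeta_*^2)$ satisfies, with probability at least $1-\delta$,
\begin{equation}\label{eq:vc}
\Bigl|\frac1n\#\{(x,y)\in S^\circ:x\in E\}-\gamma(E\cap\{f^*=y\})\Bigr|\le\zeta_*\qquad\text{for all }y\in[K]\text{ and }E\in\calE_5.
\end{equation}
Fix a clean sample satisfying \eqref{eq:vc} and an arbitrary contamination $S$. From now on, all randomness comes from $x\sim\gamma$ and from Algorithm~\ref{alg:predict}, whose loop we imagine running forever. A subscript $t$ refers to the cell after $t$ rounds. We write $\mathcal N_t$ for its Gaussian and $U_t$ for the range of $P_t$.

\subsection{The Localization Process}

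Given the first $t$ observations, $x$ has law $\mathcal N_t$, and the next observation $z_t$ has law $\mathcal N(0,2P_t)$. Let $r_t=\dim U_t\le L$. By Bayes' rule, for every fixed point $x'$,
\begin{equation}\label{eq:bayes}
\frac{\omega_{t+1}(x')}{\omega_t(x')}=2^{r_t/2}\exp\Bigl(\frac{\|z_t\|^2}4-\frac{\|z_t-P_tg_t(x')\|^2}2\Bigr).
\end{equation}
This is a ratio of two densities of $z_t$ whose denominator is the true one. So $(\omega_t(x'))_t$ is a nonnegative martingale that starts at $1$. It follows that $a_{y,t}$, $\add_t$, $\del_t$, and $N_t=\add_t+\del_t$ are nonnegative martingales, with $\del_0\le\eta_-$ and $\add_0\le\eta_+$. This proves the first two bounds of Lemma~\ref{lem:advantage}. Also, $b_t=\min_y(a_t-a_{y,t})$ is a supermartingale.

The cells depend on the contaminated data, so we need a bound on the sampling error that holds in all of them.

\begin{lemma}\label{lem:dev}
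There is a function $\zeta_t$ of the first $t$ observations such that $\E[\zeta_t]\le3K2^{Lt}\zeta_*^{1/3}$ and
\[
\Bigl|\frac1n\sum_{x':(x',y)\in S^\circ}\omega_t(x')\one_E(x')-\mathcal N_t(E\cap\{f^*=y\})\Bigr|\le\zeta_t\qquad\text{for all }y\in[K]\text{ and }E\in\calE_4.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bayes}, $\omega_t\le\Lambda_t:=\prod_{j<t}2^{r_j/2}e^{\|z_j\|^2/4}$ everywhere. Write $\omega_t=\int_0^{\Lambda_t}\one\{\omega_t>u\}\,du$. Each level set is given by a quadratic inequality, so \eqref{eq:vc} bounds the left side by $\Lambda_t\zeta_*$. The left side is also at most $1+c_t$, where $c_t$ is the total weight of $S^\circ$ in the cell. Take $\zeta_t=\min\{\Lambda_t\zeta_*,1+c_t\}$.

Given the past, the square root of the $j$-th factor of $\Lambda_t$ has mean $2^{3r_j/4}\le2^L$. Hence $\Prb[\Lambda_t>\Lambda]\le2^{Lt}\Lambda^{-1/2}$ for every $\Lambda>0$. We have $\E[c_t]=1$ and $c_t\ge1-K\Lambda_t\zeta_*$, so
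\[
\E[c_t\one\{\Lambda_t>\Lambda\}]=1-\E[c_t\one\{\Lambda_t\le\Lambda\}]\le\Prb[\Lambda_t>\Lambda]+K\Lambda\zeta_*.
\]
Thus $\E[\zeta_t]\le(K+1)\Lambda\zeta_*+2\cdot2^{Lt}\Lambda^{-1/2}$. Choose $\Lambda=\zeta_*^{-2/3}$.
\end{proof}

Next we freeze the hidden directions along which the cell is already very thin. Let $\Gamma_t=WM_tM_t^\top W^\top$, and let $\Pi_t$ project onto its eigenvectors with eigenvalue above $\tau$. Define
\[
f_t(x)=F\bigl(Wm_t+\Pi_tW(x-m_t)\bigr),\qquad\rho_t=\mathcal N_t(f_t\ne f^*),\qquad V_t=\mathrm{range}(M_t^\top W^\top\Pi_t).
\]
In local coordinates, $f_t$ depends only on $P_{V_t}g$. Call the cell \emph{quiet} if $V_t$ is $\beta$-orthogonal to $U_t$, and \emph{active} otherwise. These notions are used only in the analysis.

\begin{lemma}\label{lem:active}
Every path contains at most $T_0$ active cells. Moreover, $\E[\rho_t]\le(\sigma+k)\tau^{1/3}$ for all $t$.
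\end{lemma}

\begin{proof}
We have $\Gamma_{t+1}=\Gamma_t-\frac12WM_tP_tM_t^\top W^\top\preceq\Gamma_t$. In an active cell there is a unit vector $v=M_t^\top W^\top u$ with $u\in\mathrm{range}(\Pi_t)$ and $\|P_tv\|^2>\beta$. Since $1=u^\top\Gamma_tu\ge\tau\|u\|^2$,
\[
u^\top(\Gamma_t-\Gamma_{t+1})u>\frac\beta2\ge\frac\beta4\,u^\top(\Gamma_t+\tau I)u.
\]
So $\det(\Gamma_t+\tau I)$ never increases, and each active cell multiplies it by at most $1-\beta/4$. It starts below $2^k$ and stays above $\tau^k$. This proves the first claim.

For the second, let $\Delta=(I-\Pi_t)W(x-m_t)$, so that $f_t(x)=F(Wx-\Delta)$. Given the observations, $\|\Delta\|^2$ has mean $\mathrm{tr}((I-\Pi_t)\Gamma_t)\le k\tau$. Unconditionally, $Wx\sim\gamma_k$. If $f_t(x)\ne f^*(x)$, then $\|\Delta\|\ge r$ or $Wx\in\partial_rF$. This has probability at most $k\tau/r^2+\sigma r$. Take $r=\tau^{1/3}$.
\end{proof}

\subsection{Quiet Cells}

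Let $e_t=(\rho_t+B\zeta_t)/\alpha$.

\begin{lemma}\label{lem:quiet}
In a quiet cell, every label $y$ satisfies
\[
a_y\le2\alpha\,\del+e_t\qquad\text{or}\qquad\theta_y\le\mathcal N_t(f_t=y)+8\alpha.
\]
\end{lemma}

\begin{proof}
We work in local coordinates, where $\mathcal N_t$ becomes $\gamma$, and drop the subscript $t$. Let $A=\{f^*=y\}$, $A'=\{f_t=y\}$, and $\pi=\gamma(A)$. Suppose that the first alternative fails. Then $a_y>0$, and
\begin{equation}\label{eq:heavy}
\rho+B\zeta\le\alpha a_y,\qquad\pi\le i_y+\del+\zeta\le a_y+\frac{a_y}{2\alpha}+\alpha a_y\le\frac{a_y}\alpha.
\end{equation}

Let $V'=\mathrm{range}(M^\top W^\top)$, and let $V''$ be the orthogonal complement of $V$ in $V'$. The set $A$ depends only on $P_{V'}g$, and $A'$ depends only on $P_Vg$. Define
\[
G=\bigl\{g:\|P_{V''}g\|^2\le R_0^2,\ \|g-P_{V'}g\|^2\le R_0^2d\bigr\}.
\]
By independence, Markov's inequality, and $\gamma(A')\le\pi+\rho\le2a_y/\alpha$,
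\begin{equation}\label{eq:G}
\gamma(A\setminus G)\le\rho+\frac{k\,\gamma(A')}{R_0^2}+\frac\pi{R_0^2}\le\rho+\alpha a_y.
\end{equation}

Let $\nu^\circ$ be the weighted measure of the examples of $S^\circ$ with label $y$. Let $\iota$ be the part of $\nu^\circ$ that lies in $G$ and was not deleted, divided by $a_y$. Then $\iota\le\nu_y/a_y$. We check the hypotheses of Theorem~\ref{thm:filter} for $\iota$. Suppose that $E\in\calE_3$, $\deg q\le\ell$, and $q^2\le B$ on $E$. Applying Lemma~\ref{lem:dev} to the level sets of $q^2$ and integrating gives
\begin{equation}\label{eq:layer}
\nu^\circ(q^2\one_E)\le\gamma(q^2\one_{A\cap E})+B\zeta\le\gamma(q^2\one_{A\cap E})+\alpha a_y.
\end{equation}

\emph{Hypothesis (a).} Let $u\perp V$ be a unit vector. On $G$ we have $(u\cdot g)^2\le R_0^2(d+1)\le B$. Split $u$ into its components in $V''$ and in $(V')^\perp$. The first contributes at most $R_0$ to $|u\cdot g|$ on $G$, and the contribution of the second is independent of $A$. Hence $\gamma((u\cdot g)^2\one_{A\cap G})\le2R_0^2\pi+2\pi$. By \eqref{eq:heavy} and \eqref{eq:layer}, $\iota((u\cdot g)^2)\le4R_0^2/\alpha+\alpha\le\kappa_1$.

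\emph{Hypothesis (b).} Let $\|q\|=1$ and $E=G\cap\{\|P_Vg\|\le R\}$. On $E$ we have $\|g\|^2\le R^2+R_0^2(d+1)$, so $q^2\le B$ by Fact~\ref{fact:hermite}. We also have $\|P_{V'}g\|^2\le R^2+R_0^2$ on $E$. Conditioning on $P_{V'}g$ and using the same fact gives
\[
\gamma(q^2\one_{A\cap E})\le3\pi(2+k+R^2+R_0^2)^\ell\le\tfrac34\kappa_2a_y.
\]
By \eqref{eq:layer}, $\iota(q^2\one_E)\le\frac34\kappa_2+\alpha\le\kappa_2$.

By affine closure, $f_t$ is a member of $\calF$ in orthonormal coordinates on $V$, padded with unused coordinates. Take an upper sandwiching polynomial for label $y$ and average it over the unused coordinates. This gives a polynomial $p$ of degree at most $\ell$ that depends only on $P_Vg$, with $p\ge\one_{A'}$ and $\gamma(p)\le\gamma(A')+\alpha\le2$. Since the cell is quiet, $V$ is $\beta$-orthogonal to the subspace returned for label $y$. Theorem~\ref{thm:filter} yields $\iota(\{p\ge1\})\le\gamma(A')+5\alpha$.

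Finally, $A\cap\{p<1\}\subseteq A\setminus A'$. Lemma~\ref{lem:dev}, \eqref{eq:G}, and \eqref{eq:heavy} give
\begin{align*}
i_y&\le a_y\,\iota(\{p\ge1\})+\nu^\circ(G^c)+\nu^\circ(\{p<1\})\\
&\le a_y(\gamma(A')+5\alpha)+(\rho+\alpha a_y+\zeta)+(\rho+\zeta)\le a_y(\gamma(A')+8\alpha).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:quietadv}
In a quiet cell, $\Adv_t\le16K\alpha N_t+2Ke_t$ and $b_t\le2N_t+2Ke_t$.
\end{lemma}

\begin{proof}
For $s\ge b$, at most one label has $a_y>s$, so the expression that defines $\Adv$ is nonincreasing in $s$. We may therefore assume that $s\le b$. The labels that satisfy the first alternative of Lemma~\ref{lem:quiet} contribute at most $K(2\alpha\,\del+e_t)$ to the sum. The remaining labels have $\sum_y\theta_y\le1+8K\alpha$. Thus
\[
\Adv\le8K\alpha\,b+K(2\alpha\,\del+e_t).
\]
Substitute $b\le\add+\Adv$ from \eqref{eq:adv}, and use $8K\alpha\le1/2$. This gives the first bound. The second follows from the first and \eqref{eq:adv}.
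\end{proof}

\subsection{Stopping at a Random Depth}

\begin{proof}[Proof of Lemma~\ref{lem:advantage}]
Let $\eps_1=\max_{t\le T}\E[e_t]$. Let $t_*$ be the depth of the first quiet cell. It is a stopping time, and $t_*\le T_0$ by Lemma~\ref{lem:active}. Optional stopping and Lemma~\ref{lem:quietadv} give
\begin{equation}\label{eq:minority}
\E[b_{T_0}]\le\E[b_{t_*}]\le2N_0+2K(T_0+1)\eps_1.
\end{equation}

Let $y_0$ be a heaviest label at depth $T_0$, and put $Y_t=a_t-a_{y_0,t}$ for $t\ge T_0$. This is a nonnegative martingale with $Y_{T_0}=b_{T_0}$ and $Y_t\ge b_t\ge\Adv_t$. Whether cell $t$ is active is determined by the first $t$ observations. Therefore
\[
\sum_{t=T_0+1}^T\E[\Adv_t\one\{\text{cell $t$ is active}\}]\le\E\Bigl[Y_T\sum_{t=T_0+1}^T\one\{\text{cell $t$ is active}\}\Bigr]\le T_0\,\E[b_{T_0}].
\]
Divide by $T-T_0\ge T_0/\alpha$, apply \eqref{eq:minority}, and bound the quiet cells by Lemma~\ref{lem:quietadv}. We obtain
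\[
\E[\Adv_{\mathbf t}]\le16K\alpha N_0+2K\eps_1+\alpha\bigl(2N_0+2K(T_0+1)\eps_1\bigr)\le17K\alpha N_0+4KT_0\eps_1.
\]
Here $17K\alpha\le\mu/4$ and $N_0\le\eta_-+\eta_+$. Also, the quantity $\zeta$ of Lemma~\ref{lem:cell} is at most $\zeta_{\mathbf t}\le e_{\mathbf t}$. So the two remaining bounds hold once $4KT_0\eps_1\le\eps/4$.

By Lemmas~\ref{lem:dev} and~\ref{lem:active},
\[
T_0\eps_1\le\frac{T_0}\alpha\Bigl((\sigma+k)\tau^{1/3}+3KB\,2^{LT}\zeta_*^{1/3}\Bigr).
\]
The product $T_0\tau^{1/3}$ is at most a constant times $\tau^{1/6}$. Choosing $\tau=\eps^6/C_1$ for a large constant $C_1$ makes the first term at most $\eps/(32K)$. Then $T=O(\log(2/\eps))$ and $2^{LT}=(2/\eps)^{O(1)}$, while $B$ is at most a constant times $d^\ell$. Choosing $\zeta_*=d^{-3\ell}(\eps/2)^{C_2}$ for a large constant $C_2$ makes the second term at most $\eps/(32K)$. The sample size needed for \eqref{eq:vc} is then at most $d^{8\ell}(2/\eps)^C\log(2/\delta)$ for a constant $C$.
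\end{proof}

\section{The Statistical Query Lower Bound}\label{app:sq}

In this appendix the labels are $0$ and $1$, $\varphi$ is the standard normal density, and $Z\sim\mathcal N(0,1)$. We reset the notation to
\[
\alpha=\frac\mu5,\qquad q=\frac\eta{1+\alpha},\qquad t=\sqrt{\ln(1/q)},\qquad m=\Bigl\lfloor\frac{\mu}{50}\sqrt{\ln(1/\eta)}\Bigr\rfloor\le\frac{\alpha t}{10}.
\]
Let $r$ satisfy $\Prb[|Z|\le r]=q$. We take $\eta$ small enough that $m\ge1$, $t\ge8$, $r\le1$, $q\le\alpha/2$, and $\varphi(t)/(2t)\ge2q$. The last condition holds for small $q$ because $\varphi(t)=\sqrt{q/(2\pi)}$.

\begin{lemma}[Hiding a Slab]\label{lem:slab}
There is a function $\psi\colon\R\to\R$ that vanishes on $[-r,r]$ and satisfies $|\psi|\le\varphi$ and $\int|\psi|\le\alpha q$, such that
\[
A=\frac{\varphi\,\one\{|u|>r\}+\psi}{1-q}
\]
is a probability density whose first $m$ moments equal those of $Z$.
\end{lemma}

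\begin{proof}
Let $\lambda(p)=\E[p(Z)\mid|Z|\le r]-\E[p(Z)]$. It suffices to find $\psi$ with the stated support and bounds such that $\int p\psi=q\lambda(p)$ for all $p$ of degree at most $m$. Consider the functions $\psi$ that satisfy these bounds and are supported in $[-t,t]\setminus[-r,r]$. They form a convex, weakly compact subset of $L^2(\R)$, so their moment vectors form a compact convex set. By the separating hyperplane theorem, it is enough to prove
\[
\max_\psi\int p\psi\ \ge\ \frac{\alpha q}2\ \ge\ q|\lambda(p)|
\]
for every $p$ of degree at most $m$ with $\max_{[-t,t]}|p|=1$.

By Markov's inequality for polynomials, $|p'|\le m^2/t\le t$ on $[-t,t]$. So $|p|\ge1/2$, with constant sign, on a subinterval of length $1/(2t)$. After removing $[-r,r]$, this subinterval has Gaussian mass at least $\varphi(t)/(2t)-q\ge\alpha q$. Let $\psi$ be a multiple of $\varphi$ on this set, with the sign of $p$ and with $\int|\psi|=\alpha q$. This proves the first inequality.

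By Bernstein's inequality, $|p'|\le2m/t$ on $[-t/2,t/2]$. For $|u|>t/2$ we have $|p(u)|\le(2|u|/t)^m$. This is clear for $|u|\le t$, and it is Chebyshev's growth bound for $|u|>t$. Hence, for all $u$,
\[
|p(u)-p(0)|\le\frac{2m|u|}t+2\Bigl(\frac{2u}t\Bigr)^{2m}.
\]
Since $\E[Z^{2m}]\le m^m$, the last term has Gaussian mean at most $2(4m/t^2)^m\le m/t$. So $|\E[p(Z)]-p(0)|\le3m/t$. On $[-r,r]$ we have $|p(u)-p(0)|\le2m/t$. Thus $|\lambda(p)|\le5m/t\le\alpha/2$.
\end{proof}

We also need the following standard counting bound.

\begin{fact}\label{fact:count}
Let $(R_v)$ be vectors in a Hilbert space with $\|R_v\|^2\le3$ and $|\langle R_v,R_{v'}\rangle|\le3\chi$ for $v\ne v'$. If $\|\phi\|\le1$, then at most $2/\chi$ indices $v$ satisfy $|\langle\phi,R_v\rangle|>\sqrt{6\chi}$.
\end{fact}

\begin{proof}
If $j\ge1$ of these inner products have the same sign, summing them gives $j\sqrt{6\chi}<\sqrt{3j+3j^2\chi}$. Hence $j<1/\chi$.
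\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Write $x=(x_1,x')$ with $x'\in\R^{d-1}$. Let $\calV$ be a set of $\lfloor e^{\sqrt d/8}\rfloor$ unit vectors in $\R^{d-1}$ whose pairwise inner products are at most $d^{-1/4}$ in absolute value. Random vectors have this property with positive probability.

\paragraph{The instances.}
Let $I\subset\R$ be a half-line of Gaussian mass $q/(1-q)$. For $v\in\calV$ and $c\in\{0,1\}$, let
\[
f_{v,c}(x)=\one\bigl\{|v\cdot x'|\le r\ \text{ or }\ (c=1\text{ and }x_1\in I)\bigr\}.
\]
This is a function of three halfspaces. Let $\mathcal P_0$ be the distribution in which $x'$ is standard Gaussian and independent of $(x_1,y)$, and $(x_1,y)$ has density
\[
(1-q)\,\varphi(x_1)\bigl(\one\{y=0\}+\one\{y=1,\ x_1\in I\}\bigr).
\]
Let $\mathcal P_v$ have density $1+R_v(x')$ with respect to $\mathcal P_0$, where $R_v(x')=(A/\varphi)(v\cdot x')-1$. It does not depend on $c$.

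Take the product of $\gamma$ and counting measure on labels as the base measure. If $|v\cdot x'|>r$, the pair $(x,f_{v,c}(x))$ has density $1$ under the clean distribution and $1+(\psi/\varphi)(v\cdot x')$ under $\mathcal P_v$. So the total variation distance between the two distributions is at most $q+\int|\psi|\le\eta$, for both values of $c$.

\paragraph{The queries do not reveal $v$.}
Since $A\le4\varphi$, we have $\|R_v\|^2\le3$. The Hermite expansion of $R_v$ has no terms of degree at most $m$. Therefore $|\langle R_v,R_{v'}\rangle|\le3|v\cdot v'|^{m+1}\le3d^{-m/4}$ for $v\ne v'$. For a query $\phi$, the difference $\mathcal P_v(\phi)-\mathcal P_0(\phi)$ is the inner product of $\phi$ and $R_v$ in $L^2(\mathcal P_0)$. By Fact~\ref{fact:count}, it exceeds $3d^{-m/8}$ in absolute value for at most $2d^{m/4}$ vectors $v$.

Suppose that the algorithm makes at most $e^{\sqrt d/16}$ queries, each of tolerance at least $3d^{-m/8}$. Let the oracle for $\mathcal P_v$ answer $\mathcal P_0(\phi)$ whenever this is a valid answer, and answer exactly otherwise. Fix the randomness of the algorithm, and let $h$ be its output when every answer is $\mathcal P_0(\phi)$. The algorithm outputs this same $h$ for all but $2d^{m/4}e^{\sqrt d/16}=o(|\calV|)$ vectors $v$.

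\paragraph{The error.}
Identify $h(x)$ with the probability of predicting $1$. Let $H=h\cdot\one\{x_1\notin I\}$ and $O_v=\{|v\cdot x'|\le r\}$. The functions $\one_{O_v}-q$ have mean zero and norm at most $1$. By their Hermite expansions, their pairwise inner products are at most $d^{-1/4}$ in absolute value. By Fact~\ref{fact:count}, for large $d$, all but $2d^{1/4}$ vectors $v$ satisfy
\[
\gamma(H\one_{O_v})\le q\gamma(H)+\sqrt6\,d^{-1/8}\le q\gamma(H)+\alpha q.
\]
Fix such a $v$, and average the error of $h$ over $c$. The slab contributes $q-\gamma(h\one_{O_v})\ge q-\gamma(H\one_{O_v})-2q^2$. The part of $\{x_1\in I\}$ outside the slab has mass $q$ and contributes $q/2$. The rest contributes $\gamma(H)-\gamma(H\one_{O_v})$. The average error is therefore at least
\[
\frac{3q}2-2q^2-2\alpha q+(1-2q)\gamma(H)\ \ge\ \frac{3/2-3\alpha}{1+\alpha}\,\eta\ >\ \Bigl(\frac32-\mu\Bigr)\eta.
\]
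So $h$ fails for at least one value of $c$. For uniformly random $(v,c)$, the algorithm fails with probability at least $1/2-o(1)$. For large $d$, some instance therefore has failure probability above $1/3$, which is a contradiction.
\end{proof}

\end{document}
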